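# Two colours on an uncountable set when the continuum is ℵ₂

Claude

*Autonomous unpublished manuscript*

**Abstract.** Starting from a measurable cardinal, we force that $2^{\aleph_0}=\aleph_2$ and that every colouring of the pairs of reals with finitely many colours takes at most two colours on some uncountable set. Thus Shelah's relation $2^{\aleph_0}\to[\aleph_1]^2_3$ is consistent with the least possible value of the continuum.

## 1. Introduction

The symbol $\kappa\to[\mu]^n_{k,l}$ means that every $c:[\kappa]^n\to k$ takes at most $l$ values on $[H]^n$ for some $H$ of size $\mu$. The symbol $\kappa\to[\mu]^n_k$ asks only that some value be omitted.

Sierpiński [11] proved $2^{\aleph_0}\not\to[\aleph_1]^2_2$. Erdős and Hajnal [2, Problem 15(a)] asked whether the same holds with three colours. It does under CH. The known consistency results in the other direction are due to Shelah.

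* The relation $2^{\aleph_0}\to[\aleph_1]^2_3$ is consistent, with the continuum a former large cardinal [7].
* From an $\omega_1$-Erdős cardinal $\lambda$, one can force $2^{\aleph_0}=\lambda\to[\aleph_1]^n_{h(n)}$ for all $n$, for a suitable $h:\omega\to\omega$ [8, Theorem 3.1].
* For pairs, a Mahlo cardinal suffices, and the set can be larger than $\aleph_1$ [9].
* Without large cardinals, $2^{\aleph_0}=\aleph_6$ is consistent with $\aleph_5\to[\aleph_2]^2_{k,2}$ for all finite $k$ [10, Theorem 0.1]. This 2026 result gives the smallest continuum that I know of.

The case $2^{\aleph_0}=\aleph_2$ remained open (see [1]). It is also the surviving case of the conjecture of Galvin that motivated [8]. Galvin conjectured that $2^{\aleph_0}\ge\aleph_2$ is consistent with $\aleph_2\to[\aleph_1]^n_{h(n)}$. This fails for $n\ge3$, since $\aleph_2\not\to[\aleph_1]^3_{\aleph_0}$ in ZFC [13]; see also [8, §5]. We prove it for $n=2$.

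**Theorem 1.** *Let $\lambda$ be measurable. There is a proper forcing of size $\lambda$ which forces*
$$2^{\aleph_0}=2^{\aleph_1}=\aleph_2=\lambda\qquad\text{and}\qquad 2^{\aleph_0}\to[\aleph_1]^2_{k,2}\ \text{ for every finite }k.$$

The conclusion is optimal in four respects. The continuum cannot be $\aleph_1$, and the set cannot be required to have size $\aleph_2$ [12]. Two colours cannot be reduced to one [11]. Pairs cannot be replaced by triples [13].

**Corollary 2.** *If GCH holds in the ground model, then the same extension satisfies $\aleph_n\to[\aleph_1]^n_{k,2}$ for all $n\ge2$ and all finite $k$.*

So Galvin's conjecture holds with $h\equiv3$ when $\aleph_2$ is replaced by $\aleph_n$ in exponent $n$. For $n\ge3$ the cardinal $\aleph_n$ lies above the continuum, so Corollary 2 does not subsume the higher-exponent relations of [8]. Our large cardinal hypothesis is also stronger than those of [8–10], and we make no claim about Martin's axiom.

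**Method and credits.** Shelah's constructions use ccc iterations. We use a finite-condition iteration with Neeman's two-type side conditions [5], which extend Todorcevic's method of models as side conditions. The two colours are selected using saturated pairs, as in Raghavan–Todorcevic [6]; a related selection occurs in Shelah's proofs.

The new point is that the iteration can add two-coloured sets while its quotients over unused stages remain strongly proper, in the sense of Mitchell [4]. Strong properness supplies ordinals that act as mutually generic filters over countable models. These ordinals are what we need to add a further two-coloured set and still keep strong properness.

Stronger conditions are smaller. The sets $V_\alpha$ are always computed in the ground model.

## 2. Side conditions

Let $\theta$ be inaccessible. A *node* of $V_\theta$ is either

* a countable $M\prec V_\theta$, called *small*, or
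* a set $V_\delta\prec V_\theta$ with $\delta<\theta$ inaccessible, called *transitive*.

A *side condition* is a finite set of nodes that is closed under intersections and can be listed as $Q_0\in Q_1\in\dots\in Q_{n-1}$.

If $W$ is transitive, $M$ is small and $W\in M$, then $M\cap W$ is a small node belonging to $W$. So these nodes satisfy Neeman's hypotheses, and we have the following.

**Fact 3** ([5, §2, in particular Corollary 2.31]). *Let $s$ be a side condition and $Q\in s$. Then $s\cap Q$ is a side condition. If $t\in Q$ is a side condition with $t\supseteq s\cap Q$, then the closure $r$ of $s\cup t$ under intersections is a side condition, and $r\cap Q=t$. If $Q$ is transitive, then $r=s\cup t$.*

If $N$ is small and $\delta\in N$, the *trace* of $N$ at $\delta$ is $N\cap V_{\delta+1}$. Let $\operatorname{tr}_\delta(s)$ be the set of traces of the small nodes of $s$ that contain $\delta$.

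**Lemma 4.** *Let $s$ be a side condition with $V_\delta\in s$.*

1. *The set $\operatorname{tr}_\delta(s)$ is linearly ordered by inclusion. If $x\subsetneq y$ belong to it, then $x\cap\delta\in y$.*
2. *If $M\in s$ is small and $\delta\in M$, then the traces properly included in that of $M$ are exactly the members of $\operatorname{tr}_\delta(s\cap M)$.*
3. *If $s$ is the closure of a set $t$ under intersections, then $\operatorname{tr}_\delta(s)=\operatorname{tr}_\delta(t)$.*

*Proof.* Let $W$ be the next transitive node of $s$ after $V_\delta$, or $V_\theta$ if there is none. If $N\in s$ is small and $\delta\in N$, then $N\cap W$ is a node of $s$ with the same trace, lying strictly between $V_\delta$ and $W$. The nodes in this interval are small, so each is both an element and a subset of every later one. This gives (1) and (2).

A trace of an intersection of nodes of $t$ is an intersection of traces from $t$. By (1) it equals one of them, which gives (3). ∎

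## 3. The forcing

We define $\mathbb P_\theta\subseteq V_\theta$ by recursion on inaccessible $\theta$. Conditions will be pairs $p=(s_p,w_p)$, where $s_p$ is a side condition. For a generic $G$, put
$$s_G=\bigcup_{p\in G}s_p,\qquad G_\beta=G\cap V_\beta .$$
As noted in §3.3, $G_\beta$ is $\mathbb P_\beta$-generic whenever $V_\beta\in s_G$. Let $\mathbb P_0$ be the trivial forcing.

### 3.1. Frames

Suppose $\mathbb P_\delta$ is defined, $G$ is generic for it, and $\mathcal C\in V$ is a club in $[V_\delta]^{\aleph_0}$. In $V[G]$, consider a triple $(X,K,\langle A_\xi:\xi<\delta\rangle)$ such that

* $X$ is an unbounded subset of $\delta$, and $V_\beta\in s_G$ for all $\beta\in X$;
* $K\subseteq[X]^2$, and $A_\xi\subseteq X$ for every $\xi$.

Call a subset of $\delta$ *large* if it is unbounded in $\delta$. Put
$$\mathcal A=\{A_\xi:\xi<\delta\},\qquad \mathcal A_\beta=\{A_\xi:\xi<\beta\},\qquad K(\alpha)=\{\beta>\alpha:\{\alpha,\beta\}\in K\}.$$
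Two sets are *linked* if, for some $l<\omega$, one is included in $A_{2l}$ and the other in $A_{2l+1}$. For this purpose we identify a point with its singleton.

For a set $a\subseteq\delta$ that belongs to $V$ and is countable there, let
$$a^+=\{\xi\in a:A_\xi\text{ is large}\}.$$
Preorder $a^+$ by letting $\xi\preceq\eta$ iff $A_\xi\setminus A_\eta$ is bounded. Let $Y(a)$ be the set of $\beta\in X$ such that $a\subseteq\beta$ and
$$\{\xi\in a:\beta\in A_\xi\}\ \text{ meets every dense subset of }a^+\text{ that belongs to }V[G_\beta].$$

The triple is a *$\mathcal C$-frame* if the following hold for all $\beta\in X$.

* **(F1)** $\mathcal A_\beta$ is a Boolean algebra of subsets of $X$. It contains $K(\alpha)$ for every $\alpha\in X\cap\beta$, and $Y(a)$ for every $a\in([\beta]^{\le\aleph_0})^V$.
* **(F2)** If $\beta\in A\in\mathcal A_\beta$, then $A$ is large.
* **(F3)** If $\alpha\in X\cap\beta$, then $\{\xi<\alpha:\alpha\in A_\xi\}\in V[G_\beta]$.
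* **(F4)** Every large member of $\mathcal A$ has two linked large subsets in $\mathcal A$.
* **(F5)** If $A\in\mathcal A_\beta$ is large and linked to $\beta$, then $A\cap K(\beta)$ is large.
* **(F6)** If $N\in\mathcal C\cap s_G$, $a=N\cap\delta$ and $\xi\in a^+$, then $A_\xi\cap Y(a)$ is large.

A *$\delta$-datum* consists of such a club $\mathcal C$ and a nice $\mathbb P_\delta$-name that every condition forces to be a $\mathcal C$-frame. We code a datum as a subset of $V_\delta$.

### 3.2. Working parts

A *working part* at $\delta$ is a triple
$$z=(d,F,\langle\xi_i:i<n\rangle),$$
where $d$ is a $\delta$-datum, $F\subseteq\delta$ is finite, $1\le n<\omega$, and each $\xi_i<\delta$. We interpret $z$ in the frame named by $d$. The members of $F$ are its *points*, and the sets $A_{\xi_i}$ are its *marks*. The points approximate a $K$-clique, and the marks reserve room for further points.

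For a trace $x$, write $Y(x)=Y(x\cap\delta)$. For a finite set $T$ of traces and a finite $F\subseteq X$, put
$$Z(F,T)=X\cap\bigcap_{\alpha\in F}K(\alpha)\cap\bigcap_{x\in T}Y(x).$$
This set belongs to $\mathcal A$ by (F1). We call $z$ *valid for $T$* if:

* **(V1)** $F\subseteq X$, $[F]^2\subseteq K$, and the list of all points and marks is pairwise linked.
* **(V2)** $F\setminus x\subseteq Y(x)$ for every $x\in T$.
* **(V3)** $A_{\xi_i}\cap Z(F,T)$ is large for every $i<n$.

A working part $(d,F',\langle\xi'_i:i<n'\rangle)$ *refines* $z$ if $F'\supseteq F$, $n'\ge n$, and $A_{\xi'_i}\subseteq A_{\xi_i}$ for all $i<n$.

### 3.3. Conditions

Write $p{\restriction}\delta=(s_p\cap V_\delta,\ w_p{\restriction}\delta)$. A condition of $\mathbb P_\theta$ is a pair $p=(s_p,w_p)$, where $s_p$ is a side condition of $V_\theta$ and $w_p$ is a finite function. For each $\delta\in\operatorname{dom}w_p$ we require that $V_\delta\in s_p$, that $p{\restriction}\delta\in\mathbb P_\delta$, and that one of the following holds.

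* The stage $\delta$ is *idle*: $w_p(\delta)=0$.
* The stage $\delta$ is *active*: $w_p(\delta)$ is a working part at $\delta$, its datum belongs to every member of $\operatorname{tr}_\delta(s_p)$, and $p{\restriction}\delta$ forces that it is valid for $\operatorname{tr}_\delta(s_p)$.

Put $q\le p$ if $s_q\supseteq s_p$, every idle stage of $p$ is idle in $q$, and every active stage $\delta$ of $p$ is active in $q$ with the same datum and satisfies
$$q{\restriction}\delta\Vdash\text{“}w_q(\delta)\text{ refines }w_p(\delta)\text{”}.$$

If $V_\delta$ is a node, then $\mathbb P_\delta=\mathbb P_\theta\cap V_\delta$. This poset is definable from $\delta$ in $V_\theta$.

Suppose $V_\delta\in s_p$. At stages below $\delta$, the sets $s_p$ and $s_p\cap V_\delta$ have the same traces, so $p{\restriction}\delta\in\mathbb P_\delta$. Nodes belonging to $V_\delta$ contribute no traces at stages $\ge\delta$. So by Fact 3, for every $u\le p{\restriction}\delta$ in $\mathbb P_\delta$, the pair
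$$\big(s_p\cup s_u,\ w_u\cup w_p{\restriction}[\delta,\theta)\big)\tag{1}$$
is a condition below $p$ whose restriction to $\delta$ is $u$. Thus restriction is a projection on the conditions containing $V_\delta$. In particular, $G_\delta$ is generic when $V_\delta\in s_G$.

For a node $V_\gamma$ and a $\mathbb P_\gamma$-generic $G_\gamma$, define
$$\mathbb P_\theta/G_\gamma=\{p\in\mathbb P_\theta:\gamma\text{ is idle in }p\text{ and }p{\restriction}\gamma\in G_\gamma\}.$$
This is the usual quotient below the condition declaring $\gamma$ idle. For $\gamma=0$, let it be $\mathbb P_\theta$.

## 4. Strong properness of the quotients

**Proposition 5.** *Let $\theta$ be inaccessible and $M$ a small node. Suppose $\gamma=0$, or $\gamma\in M$ and $V_\gamma$ is a node. Let $G_\gamma$ be $\mathbb P_\gamma$-generic, and let $p\in\mathbb P_\theta/G_\gamma$ have $M\in s_p$.*

*Then there is $\bar p\in M\cap(\mathbb P_\theta/G_\gamma)$ such that every $q\le\bar p$ in $M\cap(\mathbb P_\theta/G_\gamma)$ is compatible with $p$ in $\mathbb P_\theta/G_\gamma$.*

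The proposition for $\theta$ has two standard consequences for a $\mathbb P_\theta$-generic $G$.

* **(G1)** Suppose $M\in s_G$ is small, and either $\gamma=0$ or $\gamma\in M$ is idle in $G$. Then $G$ meets every dense subset of $M\cap(\mathbb P_\theta/G_\gamma)$ that belongs to $V[G_\gamma]$.
* **(G2)** Suppose $N\in V$ is a countable elementary submodel of a large $H(\chi)$, or of $V_{\theta'}$ for an inaccessible $\theta'>\theta$. If $\theta\in N$ and $N\cap V_\theta\in s_G$, then $G$ is $N$-generic. Hence $N[G]\cap V=N$, the set $G\cap N$ is directed, and $N[G]$ is elementary in the corresponding extension.

We prove Proposition 5 by induction. Fix $\theta$, and assume the proposition for all smaller inaccessibles.

**Lemma 6.** *Let $s$ be a side condition of $V_\theta$ with $V_\delta\in s$, and let $d$ be a $\delta$-datum belonging to every member of $\operatorname{tr}_\delta(s)$. Let $G$ be $\mathbb P_\delta$-generic with $s\cap V_\delta\subseteq s_G$. Let $M\in s$ be small with $\delta\in M$, and let $T$ consist of the members of $\operatorname{tr}_\delta(s)$ that include the trace of $M$.*

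*Suppose $F\subseteq X\setminus M$ is finite and $F\setminus x\subseteq Y(x)$ for all $x\in T$. If $A\in\mathcal A\cap M[G]$ is large and linked to every point of $F$, then $A\cap Z(F,T)$ is large.*

*Proof.* Write $T$ as $x_0\subsetneq\dots\subsetneq x_l$. List the traces and points in the order
$$x_0,\quad F\cap(x_1\setminus x_0),\quad x_1,\quad\dots,\quad x_l,\quad F\setminus x_l,$$
taking each group of points in increasing order. If a point $\beta$ follows a trace $x$, then $\beta\in Y(x)$, so $x\cap\delta\subseteq\beta$.

By (G2), $A$ has an index in $x_0$. Go through the list, intersecting with $Y(x)$ at a trace $x$ and with $K(\beta)$ at a point $\beta$. We check that the current set $B$ stays large.

Suppose the next item is the trace $x$ of a node $N\in s$. Then $N$ contains $d$, an index of $A$, all earlier points, and $y\cap\delta$ for every earlier trace $y$. Since $N\cap V_\delta\in s_G$, (G2) gives an index for $B$ in $N$. Also $N\cap V_\delta\in\mathcal C$, because $\mathcal C\in N$. So (F6) applies.

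Suppose the next item is a point $\beta$. Then $B\in\mathcal A_\beta$ by (F1), and $B\subseteq A$ is linked to $\beta$. So (F5) applies. ∎

**Lemma 7.** *Let $p,q\in\mathbb P_\theta$. Suppose $M\in s_p$ is small, $q\in M$, and $s_p\cap M\subseteq s_q$. Let $\delta=0$ or $\delta\in\operatorname{dom}w_p\cap\operatorname{dom}w_q$. Assume that every member of $M\cap\operatorname{dom}w_p$ above $\delta$ is idle in both $p$ and $q$.*

*Let $v\in\mathbb P_\delta$ extend $p{\restriction}\delta$ and $q{\restriction}\delta$. If $\delta>0$, assume one of the following:*

* *$\delta$ is idle in both conditions, and $z=0$;*
* *$\delta$ is active in both with the same datum, and $z$ is a working part that $v$ forces to refine $w_p(\delta)$ and $w_q(\delta)$ and to be valid for $\operatorname{tr}_\delta(s_p)\cup\operatorname{tr}_\delta(s_q)$.*

*Let $r$ be the closure of $s_p\cup s_q$ under intersections. Then*
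$$p'=\big(r\cup s_v,\ \ w_v\cup\{(\delta,z)\}\cup(w_p\cup w_q){\restriction}(\delta,\theta)\big)$$
*is a common extension of $p$ and $q$, and $p'{\restriction}\delta=v$. The pair $(\delta,z)$ is omitted when $\delta=0$.*

*Proof.* By Fact 3, $r$ is a side condition and $r\cap M=s_q$. If $\delta>0$, every node of $r\cap V_\delta$ is an intersection of sets $Q\cap V_\delta$ with $Q\in s_p\cup s_q$, so it belongs to $s_v$. Hence $r\cup s_v$ is a side condition, again by Fact 3. By Lemma 4(3), its traces at stages $\ge\delta$ are those of $s_p\cup s_q$.

The requirements at stages $\le\delta$ hold by assumption. We check the active stages $\varepsilon>\delta$ in increasing order. Inductively, $p'{\restriction}\varepsilon$ is a condition. It extends the restriction of whichever of $p,q$ has $\varepsilon$ active.

If $\varepsilon$ is active in $p$, then $\varepsilon\notin M$. The small nodes of $s_q$ are subsets of $M$, so there are no new traces at $\varepsilon$.

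If $\varepsilon$ is active in $q$, then $w_q(\varepsilon)=(d,F,\bar\xi)\in M$. By Lemma 4(2), every new trace includes that of $M$. It therefore contains $d$ and includes $F$, so only (V3) needs checking. Each set $A_{\xi_i}\cap Z(F,\operatorname{tr}_\varepsilon(s_q))$ is forced to be large and to belong to $M[\dot G_\varepsilon]$. Apply Lemma 6 to it, with no points. ∎

Taking $p=(\{M\},\varnothing)$ and $\delta=0$ gives the following.

**Corollary 8.** *If $M$ is small and $q\in M\cap\mathbb P_\theta$, then adding $M$ to $s_q$ and closing under intersections gives a condition $q^M\le q$.*

### Proof of Proposition 5

First suppose that $p$ has no active stage in $M$ above $\gamma$. Put
$$\bar p=\big(s_p\cap M,\ w_p{\restriction}(M\cap[\gamma,\theta))\big).$$
This belongs to $M\cap(\mathbb P_\theta/G_\gamma)$. Given $q\le\bar p$ in that set, choose $v\in G_\gamma$ below $p{\restriction}\gamma$ and $q{\restriction}\gamma$, and apply Lemma 7 at $\gamma$.

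Otherwise, let $\delta>\gamma$ be the largest active stage of $p$ in $M$. Write
$$w_p(\delta)=(d,F,\langle\xi_i:i<n\rangle),\qquad a=M\cap\delta,\qquad \mathbb Q=\mathbb P_\delta/G_\gamma,$$
$$T=\operatorname{tr}_\delta(s_p),\qquad T_0=\operatorname{tr}_\delta(s_p\cap M),\qquad F_0=F\cap M.$$
Force with $\mathbb Q$ to obtain a $\mathbb P_\delta$-generic $G$ that extends $G_\gamma$ and contains $p{\restriction}\delta$. It suffices to find $\bar p$ in $V[G]$, since the required property of $\bar p$ is absolute to $V[G_\gamma]$.

**Step 1: represent the marks by points.** For $i<n$, choose $\eta_i$ and $\beta_i>\eta_i$ such that
$$\beta_i\in A_{\eta_i}=A_{\xi_i}\cap Z(F,T).\tag{2}$$
Take these $\beta_i$ distinct and outside $F$. Let $\beta_n,\dots,\beta_{m-1}$ list $F\setminus M$.

Every $\beta_i$, for $i<m$, belongs to $Y(a)\cap Z(F_0,T_0)$. The points of $F_0\cup\{\beta_i:i<m\}$ are pairwise linked. Fix $p^*\le p{\restriction}\delta$ in $G\cap\mathbb Q$ that forces (2) for all $i<n$.

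**Step 2: these points are mutually generic.** In $V[G_\gamma]$, let $\mathbb T$ consist of the pairs
$$(u,\bar\zeta)\in(\mathbb Q\cap M)\times a^m$$
such that $u$ forces every $A_{\zeta_i}$ to be large. Put $(u',\bar\zeta')\le(u,\bar\zeta)$ if $u'\le u$ and $u'\Vdash\zeta'_i\preceq\zeta_i$ for all $i$. Here and below, "forces" refers to $\mathbb P_\delta$ over $V$. Put
$$J=\{(u,\bar\zeta)\in\mathbb T:u\in G\text{ and }\beta_i\in A_{\zeta_i}\text{ for all }i<m\}.$$
We claim that $J$ meets every dense $D\subseteq\mathbb T$ in $V[G_\gamma]$.

Let $\beta=\min_i\beta_i$. Since $a\subseteq\beta$, we have $\gamma<\beta$ and $G\cap M=G_\beta\cap M$. By (G2), the preorder $a^+$ is computed from $G\cap M$ using the forcing relation. So it belongs to $V[G_\beta]$, as does
$$D^*=\{\bar\zeta:(u,\bar\zeta)\in D\text{ for some }u\in G\cap M\}.$$

The set $D^*$ is dense in $(a^+)^m$. Indeed, given $\bar\zeta\in(a^+)^m$, choose $u\in G\cap M$ with $(u,\bar\zeta)\in\mathbb T$. The first coordinates of the members of $D$ below $(u,\bar\zeta)$ are dense below $u$ in $\mathbb Q\cap M$. By (G1) for $\delta$ and the node $M\cap V_\delta$, one of them lies in $G$.

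Let $h_i=\{\xi\in a:\beta_i\in A_\xi\}$. By (F1) and (F2), it is an upward closed subset of $a^+$. It is directed because, by (G2), an intersection of two sets with indices in $a$ has an index in $a$. Since $\beta_i\in Y(a)$, the filter $h_i$ is generic over $V[G_{\beta_i}]$. By (F3), this model contains every $h_{i'}$ with $\beta_{i'}<\beta_i$.

By the product lemma, $\prod_{i<m}h_i$ is generic for $(a^+)^m$ over $V[G_\beta]$. It therefore meets $D^*$, which proves the claim.

**Step 3: define $\bar p$.** Call $(u,\bar\zeta)\in\mathbb T$ *realizable* if some $v\in\mathbb Q$ below both $u$ and $p^*$ forces $\beta_i\in A_{\zeta_i}$ for all $i<m$. This notion is defined in $V[G_\gamma]$, and every member of $J$ is realizable.

The conditions of $\mathbb T$ that are either not realizable or have only realizable extensions form a dense set. By Step 2, some $(u^0,\bar\zeta^0)\in J$ has only realizable extensions.

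Choose $l^*<\omega$ such that all links among $F_0\cup\{\beta_i:i<m\}$ are witnessed by sets $A_l$ with $l<l^*$. By (G2), for each $i<m$ there is $\zeta_i\in a$ with
$$A_{\zeta_i}=A_{\zeta^0_i}\cap Z(F_0,T_0)\cap\bigcap\{A_l:l<l^*,\ \beta_i\in A_l\}.$$
This set contains $\beta_i$, so it is large by (F2). Hence $\bar z=(d,F_0,\langle\zeta_i:i<m\rangle)$ is valid for $T_0$.

Choose $\bar u\le u^0$ in $G\cap M$ that forces this validity and the inclusions $A_{\zeta_i}\subseteq A_{\zeta_i^0}$, and that satisfies $s_{\bar u}\supseteq s_p\cap M\cap V_\delta$. Put
$$\bar p=\big((s_p\cap M)\cup s_{\bar u},\ \ w_{\bar u}\cup\{(\delta,\bar z)\}\cup w_p{\restriction}(M\cap(\delta,\theta))\big).$$
All its stages above $\delta$ are idle. Thus $\bar p$ is a condition in $M\cap(\mathbb P_\theta/G_\gamma)$.

**Step 4: amalgamate.** Let $q\le\bar p$ belong to $M\cap(\mathbb P_\theta/G_\gamma)$. Write
$$w_q(\delta)=(d,F',\langle\xi'_i:i<m'\rangle),\qquad T'=\operatorname{tr}_\delta(s_q).$$
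Then $F'\supseteq F_0$, $T'\supseteq T_0$ and $m'\ge m$.

By (V3) and (F4), there are $u\le q{\restriction}\delta$ in $\mathbb Q$ and indices $\zeta'_i,\zeta''_i$ for $i<m$ such that $u$ forces:
$$A_{\zeta'_i}\text{ and }A_{\zeta''_i}\text{ are linked large subsets of }A_{\xi'_i}\cap Z(F',T').\tag{3}$$
We may take $u$ and these indices in $M$. This follows by elementarity, using (G2) for $\gamma$ when $\gamma>0$.

Now $(u,\bar\zeta')\le(u^0,\bar\zeta^0)$ in $\mathbb T$, so it is realizable. Choose $v\le u,p^*$ in $\mathbb Q$ forcing
$$\beta_i\in A_{\zeta'_i}\quad\text{for all }i<m.\tag{4}$$
Let $z$ have datum $d$, points $F\cup F'$, and marks
$$
B_i=\begin{cases}
A_{\eta_i}\cap A_{\zeta'_i},& i<n,\\
A_{\zeta''_i},& n\le i<m,\\
A_{\xi'_i},& m\le i<m'.
\end{cases}
$$
Extend $v$ in $\mathbb Q$ to decide indices for these marks. Then $v$ forces that $z$ refines both $w_p(\delta)$ and $w_q(\delta)$. We check that $z$ is valid for $T\cup T'$ in any extension by a generic $G'$ containing $v$.

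*(V1).* The points outside $F'$ are the $\beta_i$ with $n\le i<m$. By (3) and (4) they lie in $Z(F',T')$, so $[F\cup F']^2\subseteq K$. Both $B_i$ and, when $n\le i<m$, the point $\beta_i$ lie within the $i$th mark of $q$. So all the required links are inherited from $q$, except the link between $\beta_i$ and $B_i$. That link follows from (3) and (4).

*(V2).* For $x\in T'$, use the validity of $w_q(\delta)$ and the fact that $\beta_i\in Z(F',T')$. If $x\in T\setminus T'$, then $x$ includes the trace of $M$. Hence $F'\subseteq x$, and the validity of $w_p(\delta)$ suffices.

*(V3).* For $i<n$, we have $B_i\subseteq Z(F,T)\cap Z(F',T')$. Also $\beta_i\in B_i\in\mathcal A_{\beta_i}$, so $B_i$ is large by (F2). For $i\ge n$, the set $B_i\cap Z(F',T')$ is large, belongs to $M[G']$, and is linked to every point of $F\setminus M$. By Lemma 6, applied to $s_p$ and $F\setminus M$, it stays large after we impose the remaining points and traces.

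Lemma 7 now gives a common extension of $p$ and $q$ whose restriction to $\delta$ is $v$. Since $v\in\mathbb Q$, this extension lies in $\mathbb P_\theta/G_\gamma$. ∎

## 5. An ideal on $\omega_2$

Let $U$ be a normal measure on $\lambda$, with ultrapower embedding $j:V\to V^*$. Let $\mathbb P=\mathbb P_\lambda$, and let $G$ be $\mathbb P$-generic. Fix a sufficiently large regular $\chi$. By Corollary 8 and (G2), $\mathbb P$ is proper.

The model $V^*$ includes $V_{\lambda+1}$ and computes the same $\mathbb P_\lambda$. In $V^*$, the set $V_\lambda$ is a node of $j(V_\lambda)$. Put $\mathbb R=j(\mathbb P)/G$, recalling that this quotient declares $\lambda$ idle.

An $\mathbb R$-generic over $V[G]$ generates a $j(\mathbb P)$-generic $G^*$ with $G^*\cap V_\lambda=G$. So $j$ extends to $j:V[G]\to V^*[G^*]$. In $V[G]$, define
$$I=\{A\subseteq\lambda:\ \Vdash_{\mathbb R}\lambda\notin j(A)\}.$$
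As usual, $I$ is a proper, normal, $\lambda$-complete ideal containing the bounded sets. In particular, $\lambda$ remains regular. Sets outside $I$ are *positive*, and $I^+$ is the family of positive sets. We write $A\subseteq_I B$ if $A\setminus B\in I$.

If $y\in V[G]$ is a bounded subset of $\lambda$, then $j(y)=y\in V^*[G]$. Consequently,
$$\text{for }I\text{-almost all }\beta,\qquad V_\beta\in s_G\ \text{ and }\ y\in V[G_\beta].\tag{5}$$

If $V_\delta\in s_G$, consider the sets $N\cap\delta$ for small $N\in s_G$ with $\delta\in N$. They are countable, form a chain by Lemma 4, and cover $\delta$ by Corollary 8. So $|\delta|\le\aleph_1$. Together with (5), this gives
$$\lambda=\aleph_2\quad\text{and}\quad 2^{\aleph_1}\le\lambda\qquad\text{in }V[G].\tag{6}$$

**Lemma 9.** *Let $N\prec H(\chi)$ be countable in $V$, with $U\in N$ and $N\cap V_\lambda\in s_G$. Every $A\in I^+\cap N[G]$ has a positive subset $A'$ such that $A'\subseteq_I\bigcup D$ for every $D\in V[G]$ that is dense in $(I^+\cap N[G],\subseteq_I)$.*

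*Proof.* For $r\in\mathbb R$, choose $f\in V$ with $r=j(f)(\lambda)$, and put $S_r=\{\beta:f(\beta)\in G\}$. Then
$$\lambda\in j(S_r)\iff r\in G^*.$$
Thus $r\mapsto S_r$ is a dense embedding of $\mathbb R$ into $(I^+,\subseteq_I)$. The objects $\mathbb R$ and $I$ are definable from $U$ and $G$, and we may take the embedding in $N[G]$.

Let $M=N\cap j(V_\lambda)$. Since $V^*$ is closed under countable sequences, $M$ is a small node in $V^*$. It contains $\lambda$, and $M\cap V_\lambda=N\cap V_\lambda$. By (G2), $\mathbb R\cap N[G]=\mathbb R\cap M$.

Choose $r\in\mathbb R\cap M$ with $S_r\subseteq_I A$, and form $r^M$ by Corollary 8 in $V^*$. Any condition of $G$ below $r{\restriction}\lambda$ that contains the node $N\cap V_\lambda$ extends $r^M{\restriction}\lambda$. So $r^M\in\mathbb R$. Put $A'=A\cap S_{r^M}$, which is positive.

Given a dense $D$, elementarity shows that
$$D'=\{t\in\mathbb R\cap M:S_t\subseteq_I B\text{ for some }B\in D\}$$
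is dense in $\mathbb R\cap M$. It belongs to $V^*[G]$, because $M$ is countable in $V^*$ and $V^*[G]$ contains all the reals of $V[G]$. By (G1) in $V^*$, with $\gamma=\lambda$, every $G^*$ containing $r^M$ meets $D'$. So $r^M$ forces $\lambda\in j(\bigcup D)$, as required. ∎

## 6. A frame for every colouring

Let $k<\omega$, and let $\dot c\subseteq V_\lambda$ be a nice name forced to be a function $[\lambda]^2\to k$. In $V[G]$, put
$$K_e(\alpha)=\{\beta>\alpha:c(\alpha,\beta)=e\}.$$
Call $(A,B)$ *$e$-saturated* if, for every positive $B'\subseteq B$,
$$\{\alpha\in A:B'\cap K_e(\alpha)\in I\}\in I.$$
This property passes to subsets of $A$ and $B$.

**Lemma 10.** *In $V[G]$ there are $e_0,e_1<k$, a positive set $X_0$, and sets $C_l\subseteq X_0$ for $l<\omega$, such that:*

1. *$C_{2l}\cap C_{2l+1}=\varnothing$, the pair $(C_{2l},C_{2l+1})$ is $e_0$-saturated, and $(C_{2l+1},C_{2l})$ is $e_1$-saturated.*
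2. *For every positive $B\subseteq X_0$ there is $l$ such that $B\cap C_{2l}$ and $B\cap C_{2l+1}$ are both positive.*

*Proof.* Every pair of positive sets can be shrunk to a pair of positive sets that is saturated for some colour. Otherwise, shrink successively for $e=0,\dots,k-1$. This gives positive $A,B$ with $B\cap K_e(\alpha)\in I$ for all $\alpha\in A$ and $e<k$, so $B\in I$, a contradiction.

An *$(e,e')$-split* is a pair of disjoint positive sets $(C,C')$ that is $e$-saturated and whose reverse is $e'$-saturated. Since $\aleph_2$ is not measurable, every positive set has two disjoint positive subsets. Applying the previous paragraph twice, we see that every positive set contains a split.

There are only finitely many pairs $(e,e')$. Hence there are a positive $A$ and a pair $(e_0,e_1)$ such that every positive subset of $A$ contains an $(e_0,e_1)$-split. Otherwise we could eliminate all the pairs by successive shrinking.

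By Corollary 8 and genericity, there is $N$ as in Lemma 9 with $c,A\in N[G]$. Let $X_0\subseteq A$ be given by that lemma. Enumerate the $(e_0,e_1)$-splits in $N[G]$, and intersect them with $X_0$ to obtain the pairs $(C_{2l},C_{2l+1})$. Then (1) holds.

Let $B\subseteq X_0$ be positive. The countable family
$$\{C\in I^+\cap N[G]:C\cap B\in I\}$$
is not dense, since otherwise Lemma 9 would give $B\in I$. So there is $C\in I^+\cap N[G]$ all of whose positive subsets in $N[G]$ meet $B$ positively. The set $C\cap A$ is positive, so it contains an $(e_0,e_1)$-split belonging to $N[G]$. This gives (2). ∎

It follows that $2^{\aleph_0}\ge\lambda$. Otherwise the map $\beta\mapsto\{l:\beta\in C_l\}$ would be constant on a positive subset of $X_0$, contradicting Lemma 10. With (6), we obtain
$$2^{\aleph_0}=2^{\aleph_1}=\aleph_2=\lambda.\tag{7}$$

**Lemma 11.** *There is a $\lambda$-datum such that $\mathbb P$ forces that $\dot c$ takes at most two values on the graph $K$ of its frame.*

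*Proof.* Fix names for the objects of Lemma 10. In $V$, choose $\mathcal H\prec H(\chi)$ of size $\lambda$ that is closed under countable sequences, includes $V_\lambda$, and contains $U$, $\dot c$ and these names. Choose a surjection $\pi:\lambda\to\mathcal H$ with $\pi(l)=\dot C_l$ for $l<\omega$.

Let $\mathcal C$ be a club in $[V_\lambda]^{\aleph_0}$ all of whose members have the form $N\cap V_\lambda$, where
$$N\prec\mathcal H\text{ is countable},\qquad U,\dot X_0\in N,\qquad N=\pi[N\cap\lambda].\tag{8}$$
We define a $\mathcal C$-frame in an arbitrary generic extension $V[G]$.

Let $B_\xi=\pi(\xi)^G$ if $\pi(\xi)$ is a name whose value is a subset of $X_0$. Otherwise let $B_\xi=\varnothing$. Then $B_l=C_l$ for $l<\omega$, and the sets $B_\xi$ enumerate the Boolean algebra
$$\mathcal B=\mathcal P(X_0)\cap\mathcal H[G].$$
This algebra contains each set $K^*(\alpha)=X_0\cap(K_{e_0}(\alpha)\cup K_{e_1}(\alpha))$.

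For $a\in([\lambda]^{\le\aleph_0})^V$, let $a^*=\{\xi\in a:B_\xi\notin I\}$, preordered by $B_\xi\subseteq_I B_\eta$. Let $Y^*(a)$ consist of the $\beta\in X_0$ such that $V_\beta\in s_G$, $a\subseteq\beta$, and $\{\xi\in a:\beta\in B_\xi\}$ meets every dense subset of $a^*$ in $V[G_\beta]$. Since $\pi{\restriction}a\in\mathcal H$, we have $Y^*(a)\in\mathcal B$.

Next define an exceptional set $E_\xi$ for each $\xi<\lambda$. If $B_\xi\in I$, put $E_\xi=B_\xi$. Otherwise let $E_\xi$ be the union of the sets
$$\{\alpha\in C_i:B_\xi\cap K^*(\alpha)\in I\}$$
over all $i,i'$ such that $B_\xi\subseteq_I C_{i'}$ and $\{i,i'\}=\{2l,2l+1\}$ for some $l$. By saturation, $E_\xi\in I$.

Let $X$ consist of the $\beta\in X_0$ such that $V_\beta\in s_G$ and:

* $\{B_\xi:\xi<\beta\}$ is a subalgebra of $\mathcal B$ containing $K^*(\alpha)$ for all $\alpha<\beta$ and $Y^*(a)$ for all $a\in([\beta]^{\le\aleph_0})^V$;
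* $\beta\notin E_\xi$ for all $\xi<\beta$;
* $\{\xi<\alpha:\alpha\in B_\xi\}\in V[G_\beta]$ for all $\alpha<\beta$.

We claim that $X_0\setminus X\in I$. Each $\alpha<\lambda$ has fewer than $\lambda$ countable subsets in $V$, and each $\beta$ under consideration is regular in $V$. So the first requirement holds for all such $\beta$ in a club. The other two hold almost everywhere by normality and (5).

Put
$$A_\xi=B_\xi\cap X,\qquad K=\{x\in[X]^2:c(x)\in\{e_0,e_1\}\}.$$
If $B_\xi\in I$, then $A_\xi\subseteq\xi+1$. So $A_\xi$ is large exactly when $B_\xi$ is positive. Applying this also to differences shows that $a^+=a^*$ as preorders. Hence $Y(a)=Y^*(a)\cap X$.

Now (F1), (F2), (F3) and (F5) follow directly from the definition of $X$. Lemma 10(2) gives (F4).

For (F6), take $N$ as in (8) with $N\cap V_\lambda\in s_G$. Put $a=N\cap\lambda$, and let $\xi\in a^*$. Note that
$$\{B_\eta:\eta\in a\}=\mathcal P(X_0)\cap N[G].$$
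Let $A'\subseteq B_\xi$ be given by Lemma 9. If $D\subseteq a^*$ is dense, then the sets $B_\eta$ for $\eta\in D$, together with the positive sets in $N[G]$ disjoint from $X_0$, are dense in $I^+\cap N[G]$. Hence
$$A'\subseteq_I\bigcup_{\eta\in D}B_\eta.$$

Consider any generic extension of $j$ with $\lambda\in j(A')$. The embedding fixes $a$, the preorder $a^*$, and all its subsets. So for every dense $D\subseteq a^*$ in $V^*[G]$, there is $\eta\in D$ with $\lambda\in j(B_\eta)$. This says that $\lambda\in j(Y^*(a))$.

Thus $A'\subseteq_I Y^*(a)$, and $A_\xi\cap Y(a)$ is large. The club $\mathcal C$, together with a nice name for this frame, is the required datum. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** The forcing $\mathbb P$ is proper, has size $\lambda$, and forces (7). Let $\dot c$ be as in §6, and let $p\in\mathbb P$. We find an extension of $p$ forcing that $\dot c$ takes at most two values on the pairs from some uncountable set.

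The datum of Lemma 11 belongs to $V^*$ and has the same property there. Indeed, $V$ and $V^*$ have the same dense subsets of $\mathbb P$, and being a $\mathcal C$-frame is absolute between $V[G]$ and $V^*[G]$. Also $j(p)=p$ and $j(\dot c)\cap V_\lambda=\dot c$.

By elementarity, there are a node $V_\delta$ of $V_\lambda$ containing $p$ and a $\delta$-datum $d$ such that $\mathbb P_\delta$ forces:
$$\dot c\cap V_\delta\text{ names a colouring of }[\delta]^2\text{ taking at most two values on the graph }K\text{ of }d.$$
Choose $u\le p$ in $\mathbb P_\delta$ and $\xi<\delta$ such that $u$ forces $A_\xi$ to be large. Then
$$p'=\big(s_u\cup\{V_\delta\},\ w_u\cup\{(\delta,(d,\varnothing,\langle\xi\rangle))\}\big)$$
is a condition below $p$.

Let $G$ be generic with $p'\in G$. Let $H$ be the set of all points occurring at stage $\delta$ in conditions of $G$. Then $[H]^2\subseteq K$. Since $(\dot c\cap V_\delta)^{G_\delta}\subseteq\dot c^G$, the colouring $\dot c^G$ takes at most two values on $[H]^2$.

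We show that $H$ is unbounded in $\delta$. Let $q\le p'$ and $\alpha<\delta$. Write $w_q(\delta)=(d,F,\bar\xi)$ and $T=\operatorname{tr}_\delta(s_q)$. Work in a $\mathbb P_\delta$-extension by a generic containing $q{\restriction}\delta$.

By (F4), choose linked large sets $B,B'\in\mathcal A$ included in $A_{\xi_0}\cap Z(F,T)$. Choose $\beta\in B$ above $\alpha$, so large that $B'$ and all the sets $A_{\xi_i}\cap Z(F,T)$ belong to $\mathcal A_\beta$. Add $\beta$ to $F$, and replace the mark $A_{\xi_0}$ by $B'$.

The resulting working part refines $w_q(\delta)$. It satisfies (V1) and (V2) by the choice of $B$ and $B'$, and it satisfies (V3) by (F5). Extend $q{\restriction}\delta$ to force these facts, and use (1). We obtain an extension of $q$ that puts $\beta$ into $H$.

So $H$ is unbounded in $\delta$. Since $\delta$ is inaccessible in $V$ and $\mathbb P$ is proper, $\delta$ has uncountable cofinality in $V[G]$. Hence $H$ is uncountable. ∎

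**Proof of Corollary 2.** Ground-model GCH, $|\mathbb P|=\lambda$ and (7) give $2^{<\aleph_n}=\aleph_n$ in the extension for every $n\ge2$. We argue by induction on $n$, starting from Theorem 1.

Let $c:[\omega_{n+1}]^{n+1}\to k$. The Erdős–Rado end-homogeneity lemma [3] says that a finite colouring of the $(n+1)$-element subsets of $(2^{<\kappa})^+$ has a set of order type $\kappa$ on which the colour of an increasing tuple depends only on its first $n$ entries. Apply it with $\kappa=\omega_n$. The induction hypothesis, applied to the induced colouring of $n$-tuples, gives an uncountable set on which $c$ takes at most two values. ∎
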